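\documentclass[a4paper]{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}\newcommand{\CS}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}_c^\infty}
\newcommand{\fh}{\mathfrak{h}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\bd}{\mathbf{d}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\M}{\mathrm{M}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\ad}{\mathrm{ad}}
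\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}

\begin{document}

\title{On smooth transfer for linear periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a central division algebra of index $d$ over a local field of characteristic zero, and let $n=md$. We prove that smooth transfer between $\GL_{2m}(D)/(\GL_m(D)\times\GL_m(D))$ and $\GL_{2n}/(\GL_n\times\GL_n)$ exists in both directions, for Schwartz functions and for compactly supported functions. One direction was known over $p$-adic fields. As a consequence we prove C. Zhang's global smooth transfer conjecture. We also prove the density of regular semisimple orbital integrals, and we obtain the same results for the Guo-Jacquet relative trace formulae, archimedean places included.
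\end{abstract}

\section{Introduction}\label{sec.intro}

\paragraph{Goal of this article}
Let $D$ be a central division algebra of index $d$ over a number field $k$, and put $n=md$. Consider the symmetric pairs
$$(G,H)=(\GL_{2m}(D),\GL_m(D)\times\GL_m(D)),\qquad (G',H')=(\GL_{2n},\GL_n\times\GL_n).$$
Integrals of cusp forms over $H$ and $H'$ are called linear periods. C. Zhang \cite{Z1} proposed to compare them by means of two relative trace formulae. This requires smooth transfer, that is, a supply of test functions on the two sides with the same orbital integrals.

The main theorem of \cite{Z1} says that, over a $p$-adic field, every test function on $G/H$ has a transfer to $G'/H'$. It leaves two problems open. The first is the transfer at the real places where $D$ ramifies. Because of it, the global transfer conjecture \cite[Conjecture 3.1]{Z1} was obtained only for $D$ split at infinity. The second is the transfer in the opposite direction \cite[Remark 5.17]{Z1}. We solve both.

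\begin{thm}\label{thm.intro}
Consider the above pairs over any local field of characteristic zero. Let ``test function'' mean either ``Schwartz function'' or ``compactly supported smooth function'' throughout.
\begin{enumerate}
\item Every test function on $G/H$ has a smooth transfer to $G'/H'$.
\item A test function on $G'/H'$ is a smooth transfer if and only if its orbital integrals vanish on the regular semisimple orbits that do not come from $G/H$.
\item On either space, a test function whose regular semisimple orbital integrals vanish is killed by every invariant tempered distribution.
\end{enumerate}
The same holds for the Guo-Jacquet pairs $(\GL_n(Q),\GL_n(E))$, where $E$ is a quadratic field extension contained in a quaternion algebra $Q$, and $H'$ is given the quadratic character attached to $E$.
\end{thm}

The precise statement is Theorem \ref{thm.main}, and the global conjecture is Theorem \ref{thm.global}.

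By descent and induction, the problem reduces to the tangent space $\fs$ of $G/H$, where the only difficulty lies at the null-cone. We construct an operator $T$, an average of dilations of $\fs$, with the following property: for every $f$, both $Tf$ and the Fourier transform of $f-Tf$ are flat along the null-cone, up to functions killed by all invariant distributions. Since $T$ is made of dilations, it respects the vanishing condition in (2). This gives the converse transfer. Over $\BR$, the decomposition $f=Tf+(f-Tf)$ is exact and holds for every Schwartz function, so we obtain more than a dense subspace of transferable functions. It remains to know that the Fourier transform is compatible with transfer. We deduce this locally from the Godement-Jacquet functional equation.

\paragraph{Some related work}
The conjecture that motivated \cite{Z1}, that a nonzero linear period persists under a cuspidal Jacquet-Langlands transfer, has been proved by Matringe, Offen and Yang \cite{MOY} without trace formulae. Chaudouard and Li \cite{CL} have established the relative trace formula for $(G,H)$ for all Schwartz functions, and they point to a comparison as the way to identities of relative characters and to factorizations of periods. Our theorem supplies the transfer of regular orbital integrals for this comparison at every place.

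For the $p$-adic Guo-Jacquet pairs \cite{Guo}, transfer in both directions is the main result of \cite{Z2}. The $p$-adic density statement on $G'/H'$, with a nontrivial quadratic character, is due to Xue \cite{X2}. We know of no earlier archimedean transfer theorem for any of these pairs in general rank. Archimedean transfer is known for Kloosterman integrals \cite{AG3}. For the Jacquet-Rallis comparison it is known on a dense subspace \cite{X1}, and for functions of polynomial type in rank two \cite{MST}. Our method uses the finiteness of the number of nilpotent orbits, so it does not apply to that comparison.

The plan of reducing transfer to its compatibility with the Fourier transform is due to Waldspurger \cite{Wa} and W. Zhang \cite{ZW}, and is also the plan of \cite{Z1,Z2}. For $p$-adic fields, Theorem \ref{thm.fourier}(1) below was proved in the last two papers, using a global argument. The inequality that controls homogeneity on the null-cone comes from Jacquet and Rallis \cite{JR}; see also \cite{AG2}. The use of $b$-functions along nilpotent orbits in Proposition \ref{prop.b} has a precedent in the work of Galina and Laurent on characters \cite{GL}.

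\paragraph{Structure of this article}
In \S\ref{sec.global} we derive the global conjecture from the local theorem, which is stated in \S\ref{sec.transfer}. In \S\ref{sec.descent} we reduce the local theorem to the tangent space. In \S\ref{sec.local} we study the Fourier transform, construct $T$, and finish the proof.

\section{Notations and conventions}

\paragraph{Schwartz spaces}
Let $F$ be a local field of characteristic zero, $|\cdot|$ its normalized absolute value, and $\psi$ a nontrivial additive character. If $F$ is $p$-adic, $\CS(X)$ means $\Cc(X)$, and tensor products and duals are algebraic. If $F$ is archimedean, our spaces are affine Nash manifolds, open subsets are taken to be semialgebraic, and $\CS(X)$ is the nuclear Fr\'echet space of Schwartz functions. A distribution is an element of the dual of $\CS(X)$, unless we say otherwise. We use the following facts from \cite{AG1} and \cite[Appendices]{AG3}. Their $p$-adic analogues are elementary.
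\begin{itemize}
\item[(S1)] For $U\subset X$ open, $\CS(U)$ is the closed subspace of $\CS(X)$ of functions vanishing with all derivatives outside $U$. Tempered functions act on $\CS(X)$ by multiplication.
\item[(S2)] A finite open cover has a subordinate tempered partition of unity.
\item[(S3)] Integration along the fibres of a surjective Nash submersion, against positive Nash densities, is a continuous surjection of Schwartz spaces.
\item[(S4)] $\CS(X\times Y)=\CS(X)\wh\otimes\CS(Y)$.
\end{itemize}

\paragraph{Group actions}
Suppose that $H$ acts on $X$ and that $\omega$ is a character of $H$ with $\omega^2=1$. We write $\CS_0(X)$ for the closed span of the functions $f(h\,\cdot)-\omega(h)f$. It is the common kernel of the $(H,\omega)$-equivariant distributions.

\paragraph{Polynomials}
Let $\CP_n$ be the space of monic polynomials of degree $n$ in $F[t]$. Given a map $\chi:X\to\CP_n$, we put $X_\Omega=\chi^{-1}(\Omega)$, and we abbreviate $(\rho\circ\chi)f$ to $\rho f$. For an \'etale $F$-algebra $L$, we give $L^\times$ the measure $|N_{L/F}l|^{-1}dl$, where $dl$ is self-dual for $\psi\circ\Tr_{L/F}$. This choice is compatible with isomorphisms and products.

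\section{Relative trace formulae}\label{sec.global}

In this section $(G,H)$ and $(G',H')$ are the pairs over $k$ from \S\ref{sec.intro}, and $\BA$ is the adele ring of $k$. For a regular semisimple $\gamma\in G(k)$, with stabilizer $H_\gamma$ in $H\times H$, the geometric side of the trace formula involves
$$I_\gamma(f)=\int_{H_\gamma(\BA)\bs(H\times H)(\BA)}f(h_1^{-1}\gamma h_2)\,dh_1\,dh_2 .$$
Define $J_{\gamma'}(f')$ on $G'$ in the same way. We say that $\gamma$ and $\gamma'$ match if their images in the symmetric spaces have the same invariant $\chi$, defined in \S\ref{sec.transfer}. Their stabilizers are then isomorphic, and we give them the same measure. The following is \cite[Conjecture 3.1]{Z1}.

\begin{thm}\label{thm.global}
For every $D$ and every $f\in\Cc(G(\BA))$, there is $f'\in\Cc(G'(\BA))$ such that, for all regular semisimple $\gamma'\in G'(k)$, we have $J_{\gamma'}(f')=I_\gamma(f)$ if $\gamma'$ matches some $\gamma\in G(k)$, and $J_{\gamma'}(f')=0$ otherwise.
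\end{thm}

\begin{proof}
We may assume $f=f_\infty\otimes\bigotimes_{v\nmid\infty}f_v$. At the finite places where $D$ splits we identify the two pairs and take $f'_v=f_v$. At the other finite places we use Theorem \ref{thm.main} and Remark \ref{rem.group}. For $f_\infty$ we use them together with Lemmas \ref{lem.product} and \ref{lem.compact}. After multiplying $f'$ by a constant to account for the measures on $H$ and $H'$, we get the identity for matching elements.

Suppose that $\gamma'$ has no match. By the proof of Lemma \ref{lem.orbits}, its invariant has an irreducible factor $p$ such that $k[t]/(p)$ does not split $D$. By the Albert-Brauer-Hasse-Noether theorem, some completion of this field does not split $D$. So $\gamma'$ has no match at some place of $k$, and its local orbital integral there is zero.
\end{proof}

\section{Smooth transfer}\label{sec.transfer}

\paragraph{Symmetric pairs}
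Let $A$ be a central simple $F$-algebra of degree $2n$. Let $\delta\in A$ satisfy $\delta^2\in F^\times$ and $\Trd\,\delta=0$. Put $E=F[\delta]$, and let $\eta$ be the character of $F^\times$ attached to $E$, trivial if $E$ is split. Let $B$ and $\fs$ be the $+1$ and $-1$ eigenspaces of $\theta=\Ad(\delta)$ on $A$. Then $B$ is an Azumaya algebra of degree $n$ over $E$, and $\dim\fs=2n^2$. Put $G=A^\times$, $H=B^\times$ and $\fh=\mathrm{Lie}(H)$. By the Skolem-Noether theorem, $g\mapsto g\theta(g)^{-1}$ identifies $G/H$ with
\begin{equation}\label{eq.S}
S=\{x\in A:\ x\theta(x)=1,\ \Trd(x\delta)=0\}.
\end{equation}
The group $H$ acts on $S$ and $\fs$ by conjugation. We assume that $(A,\delta)$ is of one of two types.
\begin{itemize}
\item[(L)] $E$ is split. Then $A=\M_{2m}(D)$ and $H=\GL_m(D)\times\GL_m(D)$.
\item[(GJ)] $E$ is a field and $A=\M_n(Q)$, where $Q=E\oplus Ej$ is a quaternion algebra, possibly split. Then $H=\GL_n(E)$.
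\end{itemize}
If $F$ is archimedean, there are no other possibilities.

Objects attached to $(\M_{2n}(F),\mathrm{diag}(1_n,-1_n))$ carry a prime. On this side we use the character and the transfer factor
$$\omega(h_1,h_2)=\eta(\det h_1h_2),\qquad \kappa(x)=\eta(\det x_{12}),$$
where $x_{12}$ is the upper right block of $x$, and $\eta$ is still attached to $E$. Thus $\kappa(h\cdot x)=\omega(h)\kappa(x)$. On the unprimed side we put $\omega=\kappa=1$.

\paragraph{Orbits}
Let $X$ be $\fs$ or $S$. For $x\in\fs$ put $z(x)=x^2$ and $y(x)=x$. For $x\in S$ put $z(x)=(x+x^{-1})/2$ and $y(x)=(x-x^{-1})/2$. In both cases $z(x)\in B$ commutes with $y(x)\in\fs$. Let $\chi(x)$ be the reduced characteristic polynomial of $z(x)$ over $E$. Its coefficients lie in $F$: over $\bar F$, the two diagonal blocks of $z(x)$ are conjugate on the dense set where $y(x)$ is invertible.

The map $\chi:X\to\CP_n$ is the categorical quotient. An element $x$ is regular semisimple if and only if $P=\chi(x)$ is separable and $y(x)$ is invertible; see \cite{JR} and \cite[\S5]{Z1}. The last condition means $P(0)\ne0$ for $\fs$, and $P(1)P(-1)\neq0$ for $S$. We call such polynomials regular. Put $\zeta=\exp(2\pi i\,\mathrm{inv}(A))$.

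\begin{lem}\label{lem.orbits}
Let $P$ be regular and $L=F[t]/(P)$. Then $\chi^{-1}(P)$ is empty or is a single $H$-orbit with stabilizer $L^\times$. It is never empty in $X'$. It is nonempty in $\fs$ if and only if
\begin{equation}\label{eq.match}
\eta\big((-1)^rP_1(0)\big)=\zeta^r\quad\text{for every monic divisor $P_1$ of $P$, where $r=\deg P_1$}.
\end{equation}
\end{lem}

\begin{proof}
Let $Q_P=(E\otimes L)\oplus(E\otimes L)y$ be the quaternion $L$-algebra with $y^2=t$ in the case of $\fs$, and $y^2=t^2-1$ in the case of $S$. A point of $\chi^{-1}(P)$ amounts to an embedding $Q_P\to A$ that extends the inclusion of $E$ and identifies $Q_P$ with the centralizer of $L$. The first assertion follows from the Skolem-Noether theorem. Such an embedding exists if and only if $A\otimes L_p$ and $Q_P\otimes_LL_p$ are Brauer equivalent for each field factor $L_p$ of $L$. This always holds on the primed side. For $\fs$ it says that $\zeta^{[L_p:F]}=\eta(N_{L_p/F}t)$, and both sides of \eqref{eq.match} are multiplicative in $P_1$.
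\end{proof}

\paragraph{Smooth transfer}
Fix Haar measures on $H$ and $H'$. For $f$ in $\CS(X)$ or $\CS(X')$ and regular $P$, put
$$O(P,f)=\int_{H_x\bs H}(\kappa f)(h^{-1}xh)\,dh\quad\text{if }P=\chi(x),$$
with $H'$ in place of $H$ on the primed side. Put $O(P,f)=0$ if the fibre over $P$ is empty. The orbit is closed, so $O(P,\cdot)$ is a distribution. It kills $\CS_0$. Let $\CO(X)$ be the space of functions $O(\cdot,f)$ with $f\in\CS(X)$, endowed with the quotient topology.

\begin{defn}
We call $f'\in\CS(X')$ a \emph{smooth transfer} of $f\in\CS(X)$ if $O(\cdot,f')=O(\cdot,f)$. We call $f'$ \emph{relevant} if $O(\cdot,f')$ vanishes outside $\chi(X)$.
\end{defn}

This agrees with the definitions in \cite{Z1,Z2}, and a transfer is always relevant.

\begin{thm}\label{thm.main}
Let $F$ be a local field of characteristic zero, let $(A,\delta)$ be of type {\rm(L)} or {\rm(GJ)}, and let $X$ be $S$ or $\fs$.
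\begin{enumerate}
\item Every $f\in\CS(X)$ has a smooth transfer $f'\in\CS(X')$. If $f$ is compactly supported, $f'$ can be taken compactly supported.
\item Every relevant $f'\in\CS(X')$ is a smooth transfer of some $f\in\CS(X)$. If $f'$ is compactly supported, $f$ can be taken compactly supported.
\item If $f\in\CS(X)$ and $O(\cdot,f)=0$, then $f\in\CS_0(X)$. The same holds for $X'$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem.group}
Integration over $H$ maps $\CS(G)$ onto $\CS(S)$ and $\Cc(G)$ onto $\Cc(S)$. It turns orbital integrals for $H\times H$ into orbital integrals for $H$. Hence (1) and (2) also hold on the groups.
\end{remark}

\begin{remark}
Our hypothesis on $(A,\delta)$ excludes only the $p$-adic pairs with $E$ a field and $A$ of index greater than $2$. We do not prove the theorem for them. The hypothesis is needed only for Theorem \ref{thm.fourier}(1), so the theorem would follow for these pairs from that statement. See \cite{Li} for identities of this kind.
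\end{remark}

\section{Descent}\label{sec.descent}

Let $\Omega\subset\CP_n$ be open. We consider two properties \emph{over $\Omega$}.
\begin{itemize}
\item[(T)] $\CO(X_\Omega)$ is the set of elements of $\CO(X'_\Omega)$ that vanish outside $\chi(X)$.
\item[(D)] Every $f\in\CS(X_\Omega)$ with $O(\cdot,f)=0$ lies in $\CS_0(X_\Omega)$.
\end{itemize}
Property (D) concerns one space, and we consider it for both $X$ and $X'$. Property (T) is trivially true if $X_\Omega$ is empty. The definitions, and the next four lemmas, also apply to finite products. They apply as well to a central simple algebra $C$ over a finite extension of $F$. In that case $C^\times$ acts by conjugation, $\chi$ is the reduced characteristic polynomial, regular means separable, and $C'$ is the split form of $C$.

\paragraph{Formal properties}

\begin{lem}\label{lem.local}
Each of {\rm(T)} and {\rm(D)} passes to open subsets and to finite unions of open sets. If $F$ is $p$-adic, each passes to arbitrary unions.
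\end{lem}

\begin{proof}
We have $O(P,\rho f)=\rho(P)O(P,f)$, and extension by zero preserves $\CS_0$. The statement on unions therefore follows from a partition of unity on the base.

Let $U\subset\Omega$ be open and $f\in\CS(X_U)$. We claim that
\begin{equation}\label{eq.factor}
f=\rho f_1,\qquad \rho\in\CS(U),\quad f_1\in\CS(X_U),
\end{equation}
where $O(\cdot,f_1)$ and $O(\cdot,f)$ have the same zeros. If $F$ is $p$-adic, take $f_1=f$. Otherwise choose a proper Nash function $w\ge1$ on $U$. Choose $c_k>0$ such that $(k+1)c_{k+1}\le c_k$ and $f_1=\sum_kc_kw^kf$ converges in the Fr\'echet space $\CS(X_U)$. The function $g(u)=\sum c_ku^k$ satisfies $0\le g^{(i)}\le g$ on $[1,\infty)$ for all $i$. Hence all derivatives of $1/g$ are rapidly decreasing. Every Nash function on $U$ is bounded by a constant times a power of $w$, so $\rho=1/g(w)$ lies in $\CS(U)$. This proves the claim.

By (S1), multiplication by $\rho$ maps $\CS(X_\Omega)$ continuously and equivariantly to $\CS(X_U)$. All of this holds for $X'$ as well. So we may apply the property over $\Omega$ to $f_1$ and multiply the result by $\rho$.
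\end{proof}

\begin{lem}\label{lem.product}
Each of {\rm(T)} and {\rm(D)} passes to products.
\end{lem}

\begin{proof}
Assume that $F$ is archimedean; the $p$-adic case is the same argument in linear algebra. Let $N_i$ be the kernel of $\CS(X_i)\to\CO(X_i)$. By (S4), $\CS(X_1\times X_2)$ maps onto $\CO(X_1)\wh\otimes\CO(X_2)$. The kernel is the closure of $N_1\otimes\CS(X_2)+\CS(X_1)\otimes N_2$.

By nuclearity, the target is the space of separately weakly continuous bilinear forms on the duals \cite[Proposition 50.4]{Tr}. The evaluations at regular polynomials span weakly dense subspaces of these duals. So such a form is determined by its values on pairs of evaluations, and the target is $\CO(X_1\times X_2)$. This proves the statement for (D).

Suppose that (T) holds for the factors. By the closed graph theorem, $\CO(X_i)$ is a closed topological subspace of $\CO(X_i')$. Its annihilator is the weakly closed span of the evaluations outside $\chi(X_i)$. An element of $\CO(X_1')\wh\otimes\CO(X_2')$ that vanishes outside $\chi(X_1)\times\chi(X_2)$ kills these annihilators in each variable. It therefore lies in $\CO(X_1)\wh\otimes\CO(X_2)$. The other inclusion is clear.
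\end{proof}

\begin{lem}\label{lem.induce}
Let $M\subset H$ be a reductive subgroup, and let $Y\subset X_\Omega$ be an $M$-stable submanifold such that $H\times^MY\to X_\Omega$ is an isomorphism. Equip $Y$ with the restrictions of $\chi$, $\omega$ and $\kappa$. Then $\CO(X_\Omega)=\CO(Y)$, and {\rm(D)} for $Y$ implies {\rm(D)} for $X_\Omega$.
\end{lem}

\begin{proof}
For $\Phi\in\CS(H\times Y)$ put
$$f_\Phi(h\cdot y)=\int_M\Phi(hm^{-1},m\cdot y)\,dm,\qquad f^\Phi(y)=\int_H\omega(h)\Phi(h,y)\,dh.$$
By (S3) these maps are onto $\CS(X_\Omega)$ and $\CS(Y)$. Since $H_y=M_y$ for $y\in Y$, Fubini's theorem gives $O(\cdot,f_\Phi)=O(\cdot,f^\Phi)$.

Let $u$ be an equivariant distribution on $X_\Omega$. Then $\Phi\mapsto u(f_\Phi)$ is equivariant for left translation on $H$. By uniqueness of Haar measure it equals $v(f^\Phi)$ for a distribution $v$ on $Y$, which is $(M,\omega)$-equivariant. Thus $f^\Phi\in\CS_0(Y)$ implies $f_\Phi\in\CS_0(X_\Omega)$.
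\end{proof}

\begin{lem}\label{lem.compact}
If $f\in\CS(X)$ and $\chi(\Supp f)$ lies in a compact set $K$, then $f\in\Cc(X)+\CS_0(X)$. The same holds for $X'$.
\end{lem}

\begin{proof}
We may assume that $F$ is archimedean. The space $X$ is a closed subvariety of a representation of $H$. For a suitable Euclidean norm, the vectors of minimal norm in their orbits form a closed cone, and they have closed orbits \cite{RS}. The invariant polynomials of positive degree have no common zero on this cone except $0$. By homogeneity they define a proper map on it. Hence the minimal vectors in $\chi^{-1}(K)$ lie in a bounded open subset $W$ of $X$. Every orbit closure contains a minimal vector, so $\chi^{-1}(K)\subset H\cdot W$.

By (S1) and (S3), $f(x)=\int_H\Phi(h,h^{-1}\cdot x)\,dh$ for some $\Phi\in\CS(H\times W)$. Every equivariant distribution takes the same value on $f$ and on $\int_H\omega(h)\Phi(h,\cdot)\,dh$. The latter function lies in $\CS(W)\subset\Cc(X)$.
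\end{proof}

\paragraph{Descendants}

\begin{prop}\label{prop.levi}
Let $n=n_1+n_2$ with $n_i>0$. Let $\Omega_i\subset\CP_{n_i}$ be open sets such that every element of $\Omega_1$ is coprime to every element of $\Omega_2$, and such that multiplication is a bijection from $\Omega_1\times\Omega_2$ onto a set $\Omega$. Then either $X_\Omega$ is empty, or
$$X_\Omega\simeq H\times^{H_1\times H_2}(X_{1,\Omega_1}\times X_{2,\Omega_2}),$$
where $X_i$ is attached to a pair of degree $2n_i$ with the same $E$ and the same Brauer class. Such an isomorphism always holds for $X'$, with $\kappa=\kappa_1\kappa_2$. Hence {\rm(T)} and {\rm(D)} hold over $\Omega$ if they hold in degree $2n_i$ over $\Omega_i$ for $i=1,2$.
\end{prop}

\begin{proof}
Multiplication is \'etale at coprime pairs, so $\Omega$ is open and $\Omega\simeq\Omega_1\times\Omega_2$. For $x\in X_\Omega$, the factorization $\chi(x)=P_1P_2$ determines the idempotent $e(x)\in F[z(x)]$ that projects onto the kernel of $P_1(z(x))$. It commutes with $x$ and has reduced rank $n_1$ in $B$. The map $e$ is equivariant, and it is Nash (analytic if $F$ is $p$-adic).

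The idempotents of reduced rank $n_1$ in $B$ form at most one $H$-orbit. If $e_1$ is one of them, put $e_2=1-e_1$, $A_i=e_iAe_i$ and $\delta_i=e_i\delta$. The stabilizer of $e_1$ is $H_1\times H_2$, and the fibre of $e$ over $e_1$ is $X_{1,\Omega_1}\times X_{2,\Omega_2}$. For $X=S$ this uses \eqref{eq.S}: the reduced trace of $e_iz(x)$ in $B$ lies in $F$, so $\Trd(e_ix\delta)=0$. The last assertion follows from Lemmas \ref{lem.product} and \ref{lem.induce}.
\end{proof}

We need the following known result. Let $C$ be a central simple algebra over a local field of characteristic zero.

\begin{thm}\label{thm.inner}
The orbital integrals of functions in $\Cc(C^\times)$ are exactly the orbital integrals of functions in $\Cc(C'^\times)$ that vanish outside $\chi(C)$. If the regular orbital integrals of $f\in\Cc(C^\times)$ vanish, then $f$ is killed by every invariant distribution on $C^\times$, tempered or not.
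\end{thm}

For $p$-adic fields, see \cite[\S B.2]{DKV} and \cite{HC}. For archimedean fields, both assertions follow from Bouaziz's characterization of orbital integrals \cite[Th\'eor\`eme 3.2]{Bo}. The only nontrivial transfer occurs for $C=\M_r(\mathbb H)$. There, both spaces consist of the Weyl-invariant functions on the regular part of $(\BC^\times)^r$ whose product with the Weyl denominator extends to a compactly supported smooth function. Indeed, $C^\times$ has no noncompact imaginary roots, and on $C'^\times$ the jumps are zero because the function vanishes on the other Cartan subgroups.

It follows that (T) and (D) hold for $C$ over any open set $U$ that is relatively compact in $\{P:P(0)\neq0\}$. To see this, factor a function on $C_U$ or $C'_U$ as in \eqref{eq.factor}. By Lemma \ref{lem.compact} and a cutoff on the base, $f_1$ is congruent modulo $\CS_0$ to a compactly supported function on the group. Apply Theorem \ref{thm.inner} to this function and multiply by $\rho$.

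\begin{prop}\label{prop.invertible}
If $P_0\in\CP_n$ and $P_0(0)\ne0$, then {\rm(T)} and {\rm(D)} hold for $\fs$ and $\fs'$ over a neighbourhood of $P_0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop.levi} and Lemma \ref{lem.local}, we may assume $P_0=p^e$ with $p$ irreducible. Let $L=F[t]/(p)$, and let $u\in L$ be the class of $t$. The norm maps a small neighbourhood $\wt\Omega$ of $(t-u)^e$, in the space of monic polynomials of degree $e$ over $L$, isomorphically onto a neighbourhood $\Omega$ of $P_0$. If $P$ is the norm of $\wt P\in\wt\Omega$, the conjugates of $\wt P$ are pairwise coprime, and $F[t]/(P)\simeq L[t]/(\wt P)$. After shrinking $\Omega$, the implicit function theorem gives an element $w_P$ of this algebra with $w_P^2=t/u$. It depends on $P$ in a Nash (or analytic) way, and $w_{P_0}$ is unipotent.

For $Z\in\fs_\Omega$ and $P=\chi(Z)$, put $s(Z)=Zw_P(Z^2)^{-1}$. Then $s(Z)^2$ is the image of $u$ in $F[Z^2]$. So $s$ maps equivariantly to
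$$\Sigma=\{Z_0\in\fs:\ p(Z_0^2)=0\}.$$
A point $Z_0\in\Sigma$ is an embedding in $A$, extending that of $E$, of the quaternion $L$-algebra $(E\otimes L)\oplus(E\otimes L)y$ with $y^2=u$. By the Skolem-Noether theorem, $\Sigma$ is empty or a single $H$-orbit. The centralizer $C$ of $Z_0$ in $B$ is central simple of degree $e$ over $L$. The map $Z\mapsto Z^2$ identifies $s^{-1}(Z_0)$ with $C_{\wt\Omega}$; its inverse is $c\mapsto Z_0w_P(c)$, where $P$ is the norm of $\chi(c)$. Thus $\fs_\Omega$ is empty or is isomorphic to $H\times^{C^\times}C_{\wt\Omega}$.

On the primed side, $\Sigma$ is nonempty, the centralizer is $\M_e(L)$, and $\omega$ is trivial on its unit group. Moreover $\kappa(Z_0w_P(c))/\kappa(Z_0)$ is the value of $\eta$ on the norm of $w_P$, and this equals $1$ if $\Omega$ is small. The proposition now follows from Lemma \ref{lem.induce} and Theorem \ref{thm.inner}.
\end{proof}

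\paragraph{Reduction to the tangent space}
The rest of the paper proves the following statement.

\begin{thm}\label{thm.lie}
Properties {\rm(T)} and {\rm(D)} hold for $\fs$ and $\fs'$ over $\CP_n$.
\end{thm}

\begin{proof}[Theorem \ref{thm.lie} implies Theorem \ref{thm.main}]
The Cayley transform $Z\mapsto(1+Z)(1-Z)^{-1}$ is an equivariant isomorphism
$$\{Z\in\fs:\chi(Z)(1)\neq0\}\longrightarrow\{x\in S:\chi(x)(-1)\ne0\}.$$
On the base it moves the roots by $a\mapsto(1+a)/(1-a)$, on both sides alike. On the primed side it multiplies $\kappa$ by $\eta(2^n\chi(Z)(1))$, a locally constant function of $\chi(Z)$. By Lemma \ref{lem.local}, (T) and (D) hold for $S$ and $S'$ over $\{P(-1)\ne0\}$. The map $x\mapsto-x$ preserves \eqref{eq.S} and changes $\kappa$ by a constant, so they also hold over $\{P(1)\neq0\}$.

If $F$ is $p$-adic, write a given polynomial as $P_1\cdot(t+1)^{n_2}$ with $P_1(-1)\ne0$. Proposition \ref{prop.levi} gives (T) and (D) over a neighbourhood of it. If $F$ is archimedean, fix $n+1$ distinct numbers $c\in(-1,1)$. For such a $c$ and for $n=n_1+n_2$, consider the polynomials with $n_1$ roots in $\mathrm{Re}>c$ and $n_2$ roots in $\mathrm{Re}<c$. These sets form a finite open cover of $\CP_n$. Each is covered by the previous paragraph, directly or through Proposition \ref{prop.levi}. In both cases Lemma \ref{lem.local} gives (T) and (D) over $\CP_n$.

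Finally, suppose that the given function is compactly supported. Multiply its counterpart by a function in $\Cc(\CP_n)$ that equals $1$ on the image of that support, and apply Lemma \ref{lem.compact}.
\end{proof}

\section{Local orbital integrals}\label{sec.local}

\subsection{The Fourier transform}

On $\fs$ and on $\fs'$ put $\wh f(Z')=\int f(Z)\psi(\Trd(ZZ'))\,dZ$, with the self-dual measure. This operator has order $4$ and preserves $\CS_0$.

\begin{thm}\label{thm.fourier}
\begin{enumerate}
\item There is a constant $c\ne0$ such that, if $f'\in\CS(\fs')$ is a transfer of $f\in\CS(\fs)$, then $\wh{f'}$ is a transfer of $c\wh f$.
\item If $f'\in\CS(\fs')$ is relevant, then so is $\wh{f'}$.
\end{enumerate}
\end{thm}

\paragraph{Characters}
Let $\pi$ be an irreducible tempered representation of $\GL_n(F)$. We regard its character $\Theta_\pi$ as a function of the characteristic polynomial. Write $\pi\eta$ for the twist by $\eta\circ\det$, and $\times$ for normalized induction. Put
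$$\Gamma(\pi)=\gamma(\tfrac12,\pi,\psi)\,\gamma(\tfrac12,\pi\eta,\psi).$$
For $\varphi$ in $\CO(\fs)+\CO(\fs')$ define
$$\ell_\pi(\varphi)=\int_{\CP_n}\varphi(P)\,\Theta_\pi(P)\,|P(0)|^{-n/2}\,|\mathrm{disc}\,P|^{1/2}\,dP ,$$
and write $\ell_\pi(f)$ if $\varphi=O(\cdot,f)$. Let $\nu$ be the absolute value of the reduced norm of $A$, so that $\nu(Z)=|\chi(Z)(0)|$ for $Z\in\fs$. On either side, up to a positive constant independent of $f$ and $\pi$,
\begin{equation}\label{eq.weyl}
\ell_\pi(f)=\int f(Z)\,\Theta(Z)\,\nu(Z)^{-n/2}\,dZ,\qquad \Theta(Z)=\kappa(Z)\Theta_\pi(\chi(Z)).
\end{equation}
This is the Weyl integration formula. On $\fs'=\M_n(F)^2$ it follows from the formula for $\M_n(F)$ by the substitution $Z=(h,h^{-1}g)$. Its Jacobian comes from an identity of differential forms over $\bar F$, so with our measures on tori it also holds on $\fs$.

\begin{lem}\label{lem.fe}
These integrals converge absolutely. There is $c_1\neq0$ such that, for all $\pi$, $f$ and $f'$,
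$$\ell_{\pi^\vee\eta}(\wh f)=c_1\Gamma(\pi)\,\ell_\pi(f),\qquad \ell_{\pi^\vee\eta}(\wh{f'})=\Gamma(\pi)\,\ell_\pi(f').$$
\end{lem}

\begin{proof}
We treat both sides at once. Write $\fs=Bw$, where $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ or $w=j$. The function $b\mapsto\Theta(bw)$ is either zero or a twisted character $\mathrm{tr}(\Pi(b)I)$. Here $\Pi$ is an irreducible tempered representation of $H$, and $I$ is a multiple of a unitary operator, as follows.
\begin{itemize}
\item On $\fs'$, we have $\Pi=\pi\eta\otimes\pi$, and $I$ exchanges the two factors.
\item In type (L), the Jacquet-Langlands correspondence \cite{DKV,BR} says that $\Theta_\pi\circ\chi$ on $\GL_m(D)$ is zero or is, up to sign, the character of a tempered representation $\sigma$. In the second case $\gamma(s,\sigma,\psi)=\pm\gamma(s,\pi,\psi)$. We take $\Pi=\sigma\otimes\sigma$.
\item In type (GJ), $\chi(bj)$ is the characteristic polynomial of $j^2b\bar b$. By Shintani's character identity, $\Pi$ is the base change of $\pi$. Its gamma factor is that of $\pi$ times that of $\pi\eta$, up to a power of the Langlands constant of $E/F$ \cite[Chapter 1, \S\S6--7]{AC}.
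\end{itemize}
In each case $\gamma(\frac12,\Pi,\psi\circ\Tr_{E/F})=c_0\Gamma(\pi)$, where $c_0\neq0$ is independent of $\pi$, and $c_0=1$ on $\fs'$.

Put $\Phi(b)=f(bw)$. Then $\Phi\nu^{n/2}$ lies in the Harish-Chandra Schwartz space of $H$. Indeed, invariant vector fields on $H$ are linear on $B$. Also, the standard lower bound for Harish-Chandra's function $\Xi$ shows that $\nu^{n/2}/\Xi$ is bounded by a product of positive powers of the singular values. On this Schwartz space, the integral against a tempered character, ordinary or twisted, converges absolutely and computes the trace (see \cite{MW}). This gives the convergence.

The Godement-Jacquet functional equation \cite{GJ} at $s=\frac12$ is the identity of operators
$$\int_B\wh\Phi(b)\Pi(b^{-1})\nu(b)^{-n/2}\,db=c_0\Gamma(\pi)\int_B\Phi(b)\Pi(b)\nu(b)^{-n/2}\,db.$$
Compose with $I$ and take traces. We have $\wh f(w^{-1}b)=\nu(w)^n\wh\Phi(b)$, and $dZ=\nu(w)^{\pm n}db$ for $Z=bw$ and $Z=w^{-1}b$ respectively. So we obtain
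$$\int\wh f(Z)\Theta(Z^{-1})\nu(Z)^{-n/2}\,dZ=c_0\Gamma(\pi)\int f(Z)\Theta(Z)\nu(Z)^{-n/2}\,dZ .$$
This also holds when $\Theta=0$. On $\fs'$ we have $\Theta(Z^{-1})=\kappa(Z)\Theta_{\pi^\vee\eta}(\chi(Z))$. On $\fs$ we have $\Theta(Z^{-1})=\zeta^{-n}\Theta_{\pi^\vee\eta}(\chi(Z))$, by \eqref{eq.match} with $r=n$. The lemma follows from \eqref{eq.weyl}.
\end{proof}

\begin{lem}\label{lem.unique}
Let $\varphi\in\CO(\fs)+\CO(\fs')$.
\begin{enumerate}
\item If $\ell_\pi(\varphi)=0$ for all tempered $\pi$, then $\varphi=0$.
\item The function $\varphi$ vanishes outside $\chi(\fs)$ if and only if
\begin{equation}\label{eq.spec}
\ell_{\pi_1\eta\times\pi_2}(\varphi)=\zeta^r\,\ell_{\pi_1\times\pi_2}(\varphi)
\end{equation}
for all $1\le r\le n$ and all irreducible tempered $\pi_1$ of $\GL_r(F)$ and $\pi_2$ of $\GL_{n-r}(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $F$ is archimedean. Then $|P(0)|^{n/2}\varphi(P)$ is the orbital integral of a Harish-Chandra Schwartz function $\phi$ on $\GL_n(F)$. For $\varphi=O(\cdot,f')$ take
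\begin{equation}\label{eq.conv}
\phi(g)=|\det g|^{n/2}\int_{\GL_n(F)}f'(h,h^{-1}g)\,\eta(\det h)\,dh,
\end{equation}
which is a convolution of such functions in the sense of (S4). In type (L), use the same formula on $\GL_m(D)$, followed by Shelstad's transfer of Harish-Chandra Schwartz functions for inner forms \cite{Sh1}. In type (GJ), apply her transfer for base change \cite{Sh2} to $\Phi\nu^{n/2}$ and translate by $j^2$.

If $F$ is $p$-adic, twist the representations by unitary unramified characters of the determinant and take Fourier coefficients. This shows that each condition may be tested on the restrictions of $\varphi$ to the sets where $|P(0)|$ is constant. For such a restriction, Proposition \ref{prop.invertible} and \eqref{eq.conv} give a function $\phi\in\Cc(\GL_n(F))$ as above.

In both cases $\ell_\pi(\varphi)=\mathrm{tr}\,\pi(\phi)$, for a suitable Haar measure. The tempered traces of such a function vanish if and only if its regular orbital integrals vanish \cite{Ka,Sh1}. This proves (1).

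For (2), let $\phi_M$ be the constant term of $\phi$ on $M=\GL_r(F)\times\GL_{n-r}(F)$. Then \eqref{eq.spec} says that $(\eta(\det g_1)-\zeta^r)\phi_M(g_1,g_2)$ has zero tempered traces. Equivalently, it has zero regular orbital integrals. By parabolic descent, this means that $\varphi(P_1P_2)=0$ whenever $\deg P_1=r$ and $\eta((-1)^rP_1(0))\ne\zeta^r$. Now apply Lemma \ref{lem.orbits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.fourier}]
If $f'$ is a transfer of $f$, Lemma \ref{lem.fe} shows that every $\ell_\pi$ kills $O(\cdot,\wh{f'})-c_1^{-1}O(\cdot,\wh f)$. So (1) follows from Lemma \ref{lem.unique}(1).

Let $f'$ be relevant. We have $\Gamma(\pi_1\times\pi_2)=\Gamma(\pi_1)\Gamma(\pi_2)$, and this number $\Gamma$ is unchanged if either factor is twisted by $\eta$. Lemma \ref{lem.fe} and \eqref{eq.spec} give
$$\ell_{\pi_1^\vee\times\pi_2^\vee}(\wh{f'})=\Gamma\,\ell_{\pi_1\eta\times\pi_2\eta}(f')=\zeta^r\Gamma\,\ell_{\pi_1\times\pi_2\eta}(f')=\zeta^r\ell_{\pi_1^\vee\eta\times\pi_2^\vee}(\wh{f'}).$$
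This is \eqref{eq.spec} for $\wh{f'}$ and the pair $(\pi_1^\vee\eta,\pi_2^\vee)$. Hence $\wh{f'}$ is relevant.
\end{proof}

\subsection{Dilations}

In this subsection $\fs$ denotes either of the two tangent spaces, and $\CS=\CS(\fs)$. Let $\Lambda=\BR_{>0}$ if $F$ is archimedean. Let $\Lambda=\varpi^{2\BZ}$ if $F$ is $p$-adic, where $\varpi$ is a uniformizer. For $\lambda\in\Lambda$ put
$$(\tau_\lambda f)(Z)=|\lambda|^{n^2}f(\lambda Z),\qquad\text{so that}\qquad\wh{\tau_\lambda f}=\tau_{\lambda^{-1}}\wh f .$$
The group $\Lambda$ acts on $\CP_n$ in such a way that $\lambda\cdot\chi(Z)=\chi(\lambda Z)$. It does not change $\kappa$, so $O(P,\tau_\lambda f)=|\lambda|^{n^2}O(\lambda\cdot P,f)$. In particular, dilations preserve relevance, and they act on $\CO(\fs)$ and $\CO(\fs')$ by the same formula.

Let $\CN=\chi^{-1}(t^n)$ be the null-cone. If $F$ is $p$-adic, we call $f$ \emph{flat} if $f\in\CS(\fs-\CN)+\CS_0$. Suppose that $F$ is archimedean. Let $\fm_k$ be the span of the polynomial functions on the real space $\CP_n$ that are homogeneous of degree at least $k$ for the action of $\Lambda$. We call $f$ \emph{flat} if $f\in\fm_k\CS+\CS_0$ for every $k$.

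\begin{thm}\label{thm.decomp}
There is a complex measure $\mu$ on $\Lambda$ such that the operator $T=\int\tau_\lambda\,d\mu(\lambda)$ has the following property: for every $f\in\CS$, the functions $Tf$ and $\wh{f-Tf}$ are flat. The measure has finite support if $F$ is $p$-adic. If $F$ is archimedean, $\int\lambda^k\,d|\mu|<\infty$ for all $k\in\BZ$.
\end{thm}

\paragraph{Inequalities}
The null-cone has finitely many orbits, both over $F$ and over $\bar F$ \cite{KR}. Each $Z\in\CN$ belongs to an $\mathfrak{sl}_2$-triple $(Z,\bd,Y)$ with $\bd\in\fh$ and $Y\in\fs$; for $Z=0$ take the zero triple. The key inequality is
\begin{equation}\label{eq.defect}
\Tr(\ad\,\bd\,|_{\fh_Z})<\dim\fs .
\end{equation}
It can be checked over $\bar F$, where it is proved in \cite[\S3]{JR} and \cite[Lemma 7.7.5]{AG2}.

\paragraph{The $p$-adic case}
Put $\tau=\tau_{\varpi^2}$. The orbit of $Z\in\CN$ carries at most one equivariant distribution $u$ up to scalars, namely $u(f)=\int_{H/H_Z}f(h\cdot Z)\omega(h)\,dh$. The element $a=\varpi^{\bd}\in H$ normalizes $H_Z$ and sends $Z$ to $\varpi^2Z$. The substitution $h\mapsto ha$ gives
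$$u(\tau f)=\omega(a)\,|\varpi|^{\,2n^2-\Tr(\ad\,\bd|_{\fh_Z})}\,u(f).$$
Filter $\CN$ by its orbits. By \eqref{eq.defect}, the $(H,\omega)$-coinvariants of $\CS(\CN)$ form a finite-dimensional space on which all eigenvalues of $\tau$ have absolute value less than $1$. Let $\beta$ be the characteristic polynomial of $\tau$ on this space. Since coinvariants are right exact, $\beta(\tau)f$ is flat for every $f$.

The Laurent polynomials $\beta(x)$ and $\beta(x^{-1})$ have no common zero in $\BC^\times$. So we can write $1=\beta(x)a_1(x)+\beta(x^{-1})a_2(x)$ in $\BC[x,x^{-1}]$. Take $T=\beta(\tau)a_1(\tau)$. Then $\wh{f-Tf}=\beta(\tau)a_2(\tau^{-1})\wh f$ is also flat. This proves Theorem \ref{thm.decomp} in this case.

\paragraph{The archimedean case}
Let $N=\dim_\BR\fs$, and let $\CE$ be the Euler vector field. The generator of $\tau_\lambda$ is $\vartheta=\CE+N/2$.

\begin{prop}\label{prop.b}
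There is a nonzero polynomial $\beta$, with all roots in $\frac12\BZ_{>0}$, such that $\beta(\vartheta)\CS\subset\fm_1\CS+\CS_0$.
\end{prop}

\begin{proof}
Let $V=\fs\otimes_\BR\BC$, and let $\mathbf H$ be the complexification of $H$. In this proof $\fh$ is the Lie algebra of $\mathbf H$, and $\CN\subset V$ is the zero set of $\fm_1$. If $F=\BC$, the pair $(\mathbf H,V)$ is a product of two copies of the original one. So in all cases $\CN$ has finitely many orbits and \eqref{eq.defect} holds with $N$ on the right.

Let $\CD$ be the algebra of polynomial differential operators on $V$. It contains $\fh$, as linear vector fields that commute with $\CE$. Put
$$\mathcal M=\CD/(\CD\fh+\CD\fm_1).$$
Let $u\in\BC[\CE]\cdot1\subset\mathcal M$ be nonzero. Then $\fh u=0$. Hence the annihilator of $u$ in $\BC[V]$ is $\fh$-stable, and the support of $u$ is a closed $\mathbf H$-stable subset of $\CN$. Applying an element of $\CD$ does not enlarge the support.

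Let $\mathbf H\cdot Z$ be an orbit that is open in the support of $u$. We claim that the support of $b_Z(\CE)u$ omits this orbit, for some nonzero polynomial $b_Z$ whose roots lie in $\frac12\BZ$ and are less than $-N/2$.

Take a triple $(Z,\bd,Y)$. Then $V=[\fh,Z]\oplus V_Y$, where $V_Y$ is the centralizer of $Y$ in $V$. Choose linear coordinates $y_1,\dots,y_r$ on $V_Y$ that diagonalize $1-\frac12\ad\,\bd$. The eigenvalues $w_i$ lie in $\frac12\BZ$ and are at least $1$. This operator has trace $N$ on $V$. On $[\fh,Z]\simeq\fh/\fh_Z$ it corresponds to $-\frac12\ad\,\bd$. Therefore
\begin{equation}\label{eq.weights}
\sum_iw_i=N-\tfrac12\Tr(\ad\,\bd\,|_{\fh_Z})>N/2 .
\end{equation}

Put $\Sigma=Z+V_Y$. The action map $q:\mathbf H\times\Sigma\to V$ is smooth near $(1,Z)$. Consider the section $1\otimes u$ of the pulled-back $\CD$-module $q^*\mathcal M$, and the vector field $\CE_\Sigma=\sum w_iy_i\partial_i$. The differential of $q$ at $(h,v)$ sends $\CE_\Sigma$ to the value at $h\cdot v$ of the field $\CE-\frac12\Ad(h)\bd$. Every element of $\BC[\CE]u$ is killed by $\fh$, so the chain rule gives
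$$b(\CE_\Sigma)(1\otimes u)=1\otimes b(\CE)u\qquad\text{for all }b\in\BC[s].$$

By transversality, $Z$ is an isolated point of $\Sigma\cap\mathbf H\cdot Z$. So near $(1,Z)$ the section $1\otimes u$ is supported on $\mathbf H\times\{Z\}$, and it is killed there by $y_1^k,\dots,y_r^k$ for some $k$. Hence it is killed by $\partial_i^ky_i^k=\prod_{j=1}^k(y_i\partial_i+j)$ for every $i$. It is thus a finite sum of eigenvectors of $\CE_\Sigma$, with eigenvalues of the form $-\sum w_ij_i$, where $1\le j_i\le k$. These are less than $-N/2$ by \eqref{eq.weights}. Let $b_Z$ be a polynomial with exactly these roots. The map of local rings defined by $q$ at $(1,Z)$ is faithfully flat, so $b_Z(\CE)u$ vanishes at $Z$. Its support is $\mathbf H$-stable, and the claim follows.

Start with $u=1$ and remove the orbits one at a time. We obtain $b(\CE)\in\CD\fh+\CD\fm_1$, where the roots of $b$ lie in $\frac12\BZ$ and are less than $-N/2$. The fields in $\fh$ have divergence zero, so taking formal transposes gives
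$$b(-\CE-N)\in\fh\CD+\fm_1\CD.$$
Since $\CD$ preserves $\CS$ and $\fh\CS\subset\CS_0$, we can take $\beta(s)=b(-s-N/2)$.
\end{proof}

If $p$ is homogeneous of degree $k$, then $\beta(\vartheta-k)(pf)=p\,\beta(\vartheta)f$. Also $\vartheta$ preserves $\CS_0$ and each $\fm_k\CS$. By induction on $k$,
\begin{equation}\label{eq.bk}
\beta_k(\vartheta)\CS\subset\fm_k\CS+\CS_0,\qquad\text{where }\beta_k(s)=\prod_{j=0}^{k-1}\beta(s-j).
\end{equation}
The roots of $\beta_k$ lie in $\frac12\BZ_{>0}$. Their multiplicities are at most $e=\deg\beta$, a bound independent of $k$.

Call a complex measure $\mu$ on $\BR_{>0}$ \emph{rapid} if $\int\lambda^kd|\mu|<\infty$ for all $k\in\BZ$. Rapid measures form an algebra under convolution. For such a measure put $\wt\mu(s)=\int\lambda^sd\mu$ and $\tau(\mu)=\int\tau_\lambda\,d\mu$. The operator $\tau(\mu)$ is defined on $\CS$, because each seminorm of $\tau_\lambda f$ is bounded by a constant times a power of $\max(\lambda,\lambda^{-1})$.

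Suppose that $\wt\mu(s_0)=0$. The function
$$\alpha(\lambda)=\lambda^{-s_0}\int_{x>\lambda}x^{s_0}d\mu(x)=-\lambda^{-s_0}\int_{x\le\lambda}x^{s_0}d\mu(x)$$
decreases rapidly at $0$ and at $\infty$. So $\mu_1=\alpha(\lambda)\,d\lambda/\lambda$ is rapid. Integration by parts gives $\wt\mu(s)=(s-s_0)\wt\mu_1(s)$ and $\tau(\mu)=(\vartheta-s_0)\tau(\mu_1)$. Iterating this and using \eqref{eq.bk}, we find:
\begin{equation}\label{eq.flat}
\text{if $\wt\mu$ vanishes to order at least $e$ on $\tfrac12\BZ_{>0}$, then $\tau(\mu)f$ is flat for all $f$.}
\end{equation}

Now put
$$a(s)=\sum_{j\ge1}\exp\Big(s^2-\frac{j^2}4\Big)\,\frac{\sin2\pi(s+j/2)}{2\pi(s+j/2)} .$$
This function is entire, and $|a(s)|\le C\exp(\mathrm{Re}(s^2)+2\pi|\mathrm{Im}\,s|)$. By Mellin inversion and a shift of contour, it is the transform of a rapid measure. It equals $0$ on $\frac12\BZ_{>0}$ and $1$ on $\frac12\BZ_{<0}$.

Choose a polynomial $R$ with $R\equiv0\bmod x^e$ and $R\equiv1\bmod(x-1)^e$. Let $\mu$ be the rapid measure with $\wt\mu=R(a)$, and let $T=\tau(\mu)$. Then $Tf$ is flat by \eqref{eq.flat}. Further, $\wh{f-Tf}=\tau(\mu')\wh f$, where $\mu'$ is rapid and $\wt{\mu'}(s)=1-R(a(-s))$. So $\wh{f-Tf}$ is flat by \eqref{eq.flat} as well. This completes the proof of Theorem \ref{thm.decomp}. \qed

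\subsection{Proof of Theorem \ref{thm.lie}}

We argue by induction on $n$, for all pairs at once. Let $P_0\ne t^n$, and write $P_0=t^{n_1}P_2$ with $P_2(0)\ne0$ and $n_1<n$. Propositions \ref{prop.levi} and \ref{prop.invertible}, with the inductive hypothesis and Lemma \ref{lem.local}, give (T) and (D) near $P_0$. Hence
\begin{equation}\label{eq.away}
\text{(T) and (D) hold over a neighbourhood of any compact $K\subset\CP_n-\{t^n\}$.}
\end{equation}

\paragraph{First part of the proof: flat functions}
We show three things: a flat $f\in\CS(\fs)$ has a transfer; a flat relevant $f'\in\CS(\fs')$ is a transfer; and a flat function with zero orbital integrals lies in $\CS_0$. If $F$ is $p$-adic, these follow at once from \eqref{eq.away}. So let $F$ be archimedean.

Let $f$ be a flat function on either side. We claim that for every $\sigma\in\Cc(\CP_n)$ and every $k$,
\begin{equation}\label{eq.decay}
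\sigma\,\tau_\lambda f=O(\lambda^k)\quad\text{in }\CS/\CS_0\text{ as }\lambda\to0 .
\end{equation}
Use the seminorms $\|g\|_l=\sup_{Z,\,|\alpha|\le l}(1+\|Z\|)^l|\partial^\alpha g(Z)|$. For each $l$ there is an $l'$, independent of $\sigma_1\in\Cc(\CP_n)$, such that $\|\sigma_1g\|_l\le C(\sigma_1)\|g\|_{l'}$. There is also an $l''$ such that $\|\tau_\lambda g\|_{l'}=O(\lambda^{-l''})$ as $\lambda\to0$. Write $f\equiv\sum p_ig_i$ modulo $\CS_0$, where the sum is finite and each $p_i$ is homogeneous of degree at least $k+l''$. Then
$$\sigma\,\tau_\lambda f\equiv\sum_i\lambda^{\deg p_i}(\sigma p_i)\,\tau_\lambda g_i,$$
and the $l$-th seminorm of the right side is $O(\lambda^k)$. This proves \eqref{eq.decay}.

On the other hand, if $\sigma$ is a tempered function that vanishes near $t^n$, then $\sigma\circ\chi$ vanishes near $0$. So $\sigma\,\tau_\lambda f=O(\lambda^{-k})$ in $\CS$ as $\lambda\to\infty$, for every $k$.

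Choose $\rho_0\in\Cc(\CP_n)$ equal to $1$ near $t^n$. Put $\rho_j(P)=\rho_0(2^{-j}\cdot P)$ and $\rho=\rho_0-\rho_{-1}$. The support $K$ of $\rho$ is compact and omits $t^n$. We have $\rho_jf=\tau_{2^{-j}}(\rho_0\tau_{2^j}f)$, and dilations have polynomial growth. By the two estimates above, $\rho_jf$ tends in $\CS/\CS_0$ to $0$ as $j\to-\infty$, and to $f$ as $j\to+\infty$. Therefore
\begin{equation}\label{eq.dyadic}
f=\sum_{j\in\BZ}\tau_{2^{-j}}f_j\quad\text{in }\CS/\CS_0,\qquad f_j=\rho\,\tau_{2^j}f .
\end{equation}
Moreover $f_j=O(2^{-k|j|})$ in $\CS/\CS_0$ for every $k$.

If $O(\cdot,f)=0$, then $O(\cdot,f_j)=0$ for all $j$. So $f_j\in\CS_0$ by \eqref{eq.away}, and $f\in\CS_0$ by \eqref{eq.dyadic}.

Let $\CO_K\subset\CO(\fs)$ and $\CO'_K\subset\CO(\fs')$ be the closed subspaces of functions that vanish outside $K\cap\chi(\fs)$. By \eqref{eq.away} and a cutoff equal to $1$ on $K$, they consist of the same functions. Evaluations are continuous on both, so the closed graph theorem shows that their Fr\'echet topologies agree.

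Now let $f$ be a flat function on $\fs$, or a flat relevant function on $\fs'$. The functions $\varphi_j=O(\cdot,f_j)$ lie in $\CO_K=\CO_K'$. They are $O(2^{-k|j|})$ for every $k$ in one of the two topologies, hence in both. Dilations have polynomial growth on both $\CO(\fs)$ and $\CO(\fs')$, so the series $\sum_j\tau_{2^{-j}}\varphi_j$ converges in both spaces. By \eqref{eq.dyadic} its pointwise sum is $O(\cdot,f)$. Thus $O(\cdot,f)\in\CO(\fs)\cap\CO(\fs')$, as required.

\paragraph{Second part of the proof: all functions}
On each side let $T$ be the operator of Theorem \ref{thm.decomp}.

Let $f\in\CS(\fs)$, and put $g=f-Tf$. By the first part, $Tf$ and $\wh g$ have transfers. Applying Theorem \ref{thm.fourier}(1) three times to $\wh g$, we see that $g$ has a transfer. Hence so does $f$.

Let $f'\in\CS(\fs')$ be relevant, and put $g'=f'-Tf'$. Since $T$ is an average of dilations, $Tf'$ and $g'$ are relevant. By Theorem \ref{thm.fourier}(2), $\wh{g'}$ is relevant. By the first part, $Tf'$ and $\wh{g'}$ are transfers. By Theorem \ref{thm.fourier}(1) again, $g'$ is a transfer, and hence so is $f'$. This proves (T).

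Finally, let $f$ be a function on either side with $O(\cdot,f)=0$. The same then holds for $Tf$ and for $g=f-Tf$. It also holds for $\wh g$, by Theorem \ref{thm.fourier}(1) with the zero function on the other side. By the first part, $Tf$ and $\wh g$ lie in $\CS_0$. The Fourier transform preserves $\CS_0$, so $f\in\CS_0$. This proves (D), and completes the proofs of Theorems \ref{thm.lie} and \ref{thm.main}. \qed

\end{document}
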